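\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{main}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\Orb}{\mathbf{O}}
\newcommand{\Hgy}{\mathrm{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cpx}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\eps}{\varepsilon}
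\newcommand{\alg}{\mathrm{alg}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\NO}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{F}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Img}{Im}

\title{Reduction by stages for affine W-algebras through formal slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two comparable nilpotent orbits of a simple Lie algebra define two affine W-algebras. Reduction by stages asks for a BRST complex on the first whose cohomology is the second. We construct one, at every level and for all Kazhdan--Lusztig modules, whenever the smaller orbit meets the degree $-2$ part of a good grading for the larger one. In type A we obtain reduction by stages and inverse reduction for all comparable orbits at all levels. We also prove the conjectures of Creutzig--Fasquel--Linshaw--Nakatsuka and of Genra--Juillard on iterated reductions.

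In every type, reduction by stages holds for all comparable orbits after a formal completion, whereas an uncompleted Hamiltonian reduction need not exist. The main tool is a Darboux theorem for vertex algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Each nilpotent orbit of a simple Lie algebra gives a one-parameter family of vertex algebras, the affine W-algebras. They all come from the same affine vertex algebra by quantum Hamiltonian reduction, and a larger orbit requires more constraints. One therefore hopes to pass from one W-algebra to another by imposing only the missing constraints.

We prove that this is possible in type A without any restriction, and in the other types under a simple condition on the orbits. The proof compares the two W-algebras in the formal neighbourhood of a point of the larger orbit.

\subsection{Context}

Let $\g$ be a simple complex Lie algebra, $f \in \g$ a nilpotent element and $k \in \C$. The Drinfeld--Sokolov functor $\Hgy_f$ sends the universal affine vertex algebra $\V^k(\g)$ to the W-algebra $\W^k(\g,f)$ \cite{FF,KRW,KW}. It is exact on the Kazhdan--Lusztig category $\KL^k(\g)$ \cite{Ara}. The associated variety of $\W^k(\g,f)$ is the Slodowy slice $S_f$.

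\subsection{Reduction by stages}

Let $f_1,f_2$ be nilpotent elements whose orbits satisfy $\Orb_1 \subseteq \overline{\Orb_2}$. Set $s = \frac12(\dim \Orb_2 - \dim \Orb_1)$, and let $\F_s$ be the vertex superalgebra of $s$ pairs of ghosts. In this paper, \emph{reduction by stages} means that there is an element $Q \in \W^k(\g,f_1) \otimes \F_s$ of ghost number one, with $Q_{(0)}Q \in \Img \partial$, and isomorphisms
\begin{align*}
\Hgy^\bullet\big(\W^k(\g,f_1) \otimes \F_s, Q_{(0)}\big) &\cong \delta_{\bullet=0}\, \W^k(\g,f_2), \\
\Hgy^\bullet\big(\Hgy_{f_1}(M) \otimes \F_s, Q_{(0)}\big) &\cong \delta_{\bullet=0}\, \Hgy_{f_2}(M).
\end{align*}
The first is an isomorphism of vertex algebras. The second is an isomorphism of modules, natural in $M \in \KL^k(\g)$.

The problem goes back to Madsen and Ragoucy \cite{MR}. Its finite analogue was studied in \cite{Mor,GJ1}. Genra and Juillard \cite[Theorem 1]{GJ2} prove the first isomorphism at all levels under conditions denoted there by $(\bigstar)$. These ask for commuting good gradings for $f_1$ and $f_2$, subject to several inclusions, with $f_2-f_1$ of bidegree $(0,-2)$.

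For generic $k$, Fasquel and Nakatsuka \cite{FN} treat all adjacent orbits in type A, including modules, and reach the other pairs by composing functors. Butson and Nair \cite{BN2} obtain reductions and inverse reductions in type A, again for generic $k$. Iterated Drinfeld--Sokolov reductions are the subject of \cite[Conjecture A]{CFLN} and \cite[Conjecture 4]{GJ2}. Cases of small rank are proved in \cite{CFLN}, and some super analogues in \cite{CKLSS}.

\subsection{Main results}

The level $k$ is arbitrary throughout, and may be critical.

\begin{main}[Subsection \ref{ss:criterion}]\label{main:criterion}
Assume that $f_2$ has a good grading $\g = \bigoplus_{j \in \Z} \g_j$ such that
\begin{equation}\tag{$\blacklozenge$}\label{condition}
\Orb_1 \cap \g_{-2} \neq \varnothing .
\end{equation}
Then reduction by stages holds for $(f_1,f_2)$.
\end{main}

The conditions $(\bigstar)$ imply \eqref{condition}, because they put both $f_2$ and $f_2-f_1$ in $\g_{-2}$. Condition \eqref{condition} also holds, in every type, in the following two cases:
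\begin{itemize}
\item $f_2$ is regular and $f_1$ is regular in a Levi subalgebra;
\item $f_2=f_1+f_0$, where $f_0$ and $f_1$ belong to commuting $\sl_2$-triples.
\end{itemize}
It is necessary among the positively graded reductions that we use (Remark \ref{remark:necessary}). In type A, several such reductions can be merged into one, and no condition remains.

\begin{main}[Subsection \ref{ss:typeA}]\label{main:typeA}
Let $\g=\sl_n$ and let $\Orb_1 \subseteq \overline{\Orb_2}$ be arbitrary.
\begin{enumerate}
\item Reduction by stages holds for $(f_1,f_2)$.
\item For some $m$, there is an embedding of vertex algebras
$$ \W^k(\sl_n,f_1) \hookrightarrow \W^k(\sl_n,f_2) \otimes \mathcal D^{\mathrm{ch}}\big((\C^\times)^m \times \C^{s-m}\big), $$
where $\mathcal D^{\mathrm{ch}}$ denotes chiral differential operators.
\end{enumerate}
\end{main}

Now take commuting $\sl_2$-triples $(e_1,h_1,f_1)$ and $(e_0,h_0,f_0)$. The centraliser of the first triple acts on $\W^k(\g,f_1)$ by currents, so the usual Drinfeld--Sokolov complex of $f_0$ can be applied. Decompose $\g = \bigoplus_{a,b} (V_a \otimes V_b)^{\oplus m_{a,b}}$ under the two triples, in this order, where $\dim V_a=a+1$.

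\begin{main}[Subsection \ref{ss:iterated}]\label{main:iterated}
Assume that $m_{a,b}=0$ whenever $a \geqslant 1$ and $b \geqslant a+2$. Let $\A(U)$ be the $\beta\gamma$-system of a symplectic space of dimension $\sum_{a \geqslant 1} m_{a,a+1}$. Then
$$ \Hgy^\bullet_{f_0}(\Hgy_{f_1}(M)) \cong \delta_{\bullet=0}\, \Hgy_{f_1+f_0}(M) \otimes \A(U), $$
naturally in $M \in \KL^k(\g)$, and as vertex algebras for $M=\V^k(\g)$. As a consequence, \cite[Conjecture 4]{GJ2} and \cite[Conjecture A]{CFLN} hold.
\end{main}

The hypothesis cannot be dropped (Example \ref{example:failure}). Our last two results concern arbitrary pairs of orbits. We write $\V^\wedge_x$ for the completion of a vertex algebra at a point $x$ of its associated variety (Subsection \ref{ss:completion}).

\begin{main}[Subsection \ref{ss:slices}]\label{main:formal}
In any type, let $\Orb_1 \subseteq \overline{\Orb_2}$ and $\xi \in S_{f_1} \cap \Orb_2$. Then
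$$ \W^k(\g,f_1)^\wedge_\xi \cong \A(\C^{2s}) \mathbin{\widehat\otimes} \W^k(\g,f_2)^\wedge_{f_2}. $$
In particular, $\W^k(\g,f_2)^\wedge_{f_2}$ is the BRST reduction of $\W^k(\g,f_1)^\wedge_\xi$ by $s$ commuting fields.
\end{main}

\begin{main}[Subsection \ref{ss:obstruction}]\label{main:obstruction}
Let $\g$ be neither of type A nor of type B. Take $f_1$ subregular and $f_2$ regular, so that $s=1$. There is no constraint $l \in \C[S_{f_1}]$ whose classical BRST complex has for cohomology exactly the algebra of Casimir functions $\C[\g]^G \cong \C[S_{f_2}]$.
\end{main}

So, for these pairs, no element $Q$ can quantise a Hamiltonian reduction of $S_{f_1}$ to $S_{f_2}$. Outside type A, we do not classify the pairs that admit an uncompleted reduction without satisfying \eqref{condition}.

\subsection{Origin of the method}

Theorem \ref{main:formal} is an affine version of Losev's decomposition theorem \cite{Los}; see \cite{BN1} for pairs of finite W-algebras in type A. The use of variational cohomology to compare W-algebras on Darboux charts is due to Butson and Nair \cite{BN2,BN3}. We work at a single point, where the W-algebra is a deformation of a free field algebra that does not depend on $k$. In general our constraints do not span a Lie algebra, and we build $Q$ by the Batalin--Fradkin--Vilkovisky method \cite{Sta}. A condition close to \eqref{condition} appears for Whittaker models over local fields in \cite{GGS}.

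\subsection{Outline}

Section \ref{s:local} defines completions and proves the Darboux theorem. Section \ref{s:brst} computes BRST cohomology in terms of formal slices. Section \ref{s:W} applies this to W-algebras and proves Theorem \ref{main:formal}. The other theorems are proved in Section \ref{s:stages}.

\subsection{Notation and convention}

We work over $\C$. The group $G$ is simply connected with Lie algebra $\g$, and we identify $\g$ with $\g^*$ by the normalised invariant form. The ghost system $\F_s$ has odd generators $\phi_i,\phi_i^*$, of ghost numbers $-1$ and $1$, with $[\phi_i{}_\lambda\phi_j^*]=\delta_{ij}$.

Most of our constructions apply both to a vertex algebra and to its modules. A \emph{natural isomorphism} between two such constructions means an isomorphism of vertex algebras, together with compatible isomorphisms of modules that are natural in the module.

\section{Vertex algebras near a point of their associated variety}\label{s:local}

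We attach a filtration to each point of the associated variety in Subsection \ref{ss:completion}. In Subsection \ref{ss:darboux} we split a $\beta\gamma$-system off the resulting completion.

\subsection{Conical vertex algebras}

Let $E$ be a finite-dimensional space with a skewsymmetric form $\omega$, possibly with a nonzero radical $\rad E$. We denote by $\A(E)$ the vertex algebra freely generated by $E$ with $[u_\lambda v]=\omega(u,v)$. As a vector space it is the polynomial algebra on the $\partial^n u$. The operator $\partial$ and the modes $u_{(n)}$, $n \geqslant 0$, act on it by derivations.

An even vertex algebra $\V$ is \emph{conical} if it has a Hamiltonian operator $w$ and is freely generated by homogeneous elements $J_1,\dots,J_r$ of weights $w_i \in \frac12\Z_{>0}$. Let $M$ be a $\frac12\Z$-graded module. It is \emph{free} if it has a finite-dimensional graded subspace $M_0$ such that the ordered products of negative modes of the $J_i$, applied to a homogeneous basis of $M_0$, form a basis of $M$. For instance, $\V$ is free with $M_0=\C\mathbf 1$.

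\emph{Coordinates} are elements $u_i=J_i+(\text{terms of lower weight})$, for some choice of the $J_i$. A \emph{word} is an expression $u_{i_1 (n_1)} \cdots u_{i_j (n_j)}m$, with $m$ in the basis of $M_0$. Its \emph{size} is $w(m)+\sum_l w_{i_l}$, and its \emph{degree} is $\sum_l(-2n_l-1)$. A \emph{monomial} is an ordered word in negative modes. By triangularity, the monomials form a basis of $M$.

\begin{lemma}\label{lemma:straightening}
Every word is a linear combination of monomials of no greater size and no smaller degree.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{eq:modes}
(u_{(m)}a)_{(n)}=\sum_{j \geqslant 0}(-1)^j\binom mj\big(u_{(m-j)}a_{(n+j)}-(-1)^m a_{(m+n-j)}u_{(j)}\big).
\end{equation}
Let $a \in \V$ be a monomial of size $\sigma$ and degree $p$. By \eqref{eq:modes}, $a_{(n)}$ is a sum, finite on each vector, of products of modes of the $u_i$. Each product adds $\sigma$ to the size of a word and $p-2n-2$ to its degree.

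Argue by induction on the size. For $l \geqslant 0$, the element $u_{i(l)}u_j$ has weights at most $w_i+w_j-1$. It is therefore a combination of monomials of size at most $w_i+w_j-1$ and of nonnegative degree. Since
$$ [u_{i(m)},u_{j(n)}]=\sum_{l \geqslant 0}\binom ml (u_{i(l)}u_j)_{(m+n-l)}, $$
exchanging two adjacent modes changes a word by words of smaller size and no smaller degree. So we may reorder the modes. If a mode $u_{i(n)}$ has $n \geqslant 0$, move it to the right. Then $u_{i(n)}m$ is a combination of monomials of size at most $w_i+w(m)-1$ and of degree at least $0>-2n-1$.
\end{proof}

Take $u_i=J_i$. The weight of a monomial minus its size is its number of derivatives. Hence the $p$-th term of the Li filtration \cite{Li} of $M$ is spanned by the monomials with at least $p$ derivatives. In particular, the associated variety of $\V$ is the Poisson variety $X=\operatorname{Spec}\C[J_1,\dots,J_r]$.

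\subsection{Completion at a point}\label{ss:completion}

Fix $x \in X$ and coordinates that vanish at $x$. Let $\Fil^pM$ be the span of the monomials of degree at least $p$, so that $\Fil^pM=M$ for $p \leqslant 0$. By Lemma \ref{lemma:straightening} and \eqref{eq:modes},
\begin{equation}\label{eq:filtration}
(\Fil^p\V)_{(n)}\Fil^qM \subseteq \Fil^{p+q-2n-2}M .
\end{equation}
The space $\Fil^1\V$ is the preimage of the maximal ideal of $x$. Moreover, $\Fil^pM$ is spanned by the $a^1_{(n_1)} \cdots a^j_{(n_j)}m$ with $a^l \in \Fil^1\V$, $m \in M$ and $\sum_l(-2n_l-1) \geqslant p$. So the filtration depends only on $x$, and module homomorphisms preserve it.

Let $E=\gr^1\V=T^*_xX$, and let $\omega$ be the Poisson tensor at $x$. As $\gr^p$ vanishes for $p<0$, we get
$$ \gr\V=\A(E), \qquad \gr M=\A(E) \otimes M_0 . $$

Form the Rees module $M_\eps=\sum_p \eps^{-p}\Fil^pM \subseteq M[\eps^{\pm1}]$, and multiply the $n$-th product by $\eps^{2n+2}$. This only rescales the variable of the fields. By \eqref{eq:filtration}, $\V_\eps$ is a vertex algebra over $\C[\eps]$ and $M_\eps$ is a module over it. The fibres of $M_\eps$ at $\eps=0$ and $\eps=1$ are $\gr M$ and $M$. We denote its $\eps$-adic completion by $M^\wedge_x$, or simply $M^\wedge$.

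More generally, a \emph{formal vertex algebra} is a topologically free $\C[[\eps]]$-module $\fV$ with compatible vertex algebra structures on the $\fV/\eps^N$, such that $\fV/\eps=\A(E)$ for some $E$. We require these quotients to be graded by a degree, for which $E$, $\eps$ and the $n$-th product have degrees $1$, $-1$ and $-2n-2$. A \emph{formal module} $\fM$ is defined likewise, with $\fM/\eps=\A(E) \otimes M_0$ and $M_0$ in degree zero.

We shall meet two kinds of \emph{symmetries}. The first is a second Hamiltonian operator $\Delta$, commuting with $w$, for which the coordinates are homogeneous. The second is a reductive Lie algebra acting semisimply by derivations, preserving the gradings and the point $x$. Every choice made below is that of a complement, or of a preimage under an equivariant linear map. \emph{We always make these choices compatibly with the degree and with the symmetries present.}

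When $\Delta$ is present, let $\fM^{\mathrm{fin}}$ be the span of the elements that are homogeneous for both the degree and $\Delta$. Set $\fM^\alg=\fM^{\mathrm{fin}}/(\eps-1)$. The component of $M^\wedge$ of degree $q$ and weight $c$ is $\varprojlim_p \Fil^qM(c)/\Fil^pM(c)$, where $M(c)$ is the $\Delta$-eigenspace. Hence
$$ (M^\wedge)^\alg=\bigoplus_c \varprojlim_p M(c)/\Fil^pM(c) \supseteq M, $$
with the original products extended by continuity.

\subsection{Formal slices}\label{ss:darboux}

\begin{theorem}\label{theorem:darboux}
Let $\fV$ be a formal vertex algebra, $\fM$ a formal module, and $U \subseteq E$ a symplectic subspace.
\begin{enumerate}
\item The inclusion $\A(U) \subseteq \fV/\eps$ lifts to a homomorphism $\sigma : \A(U) \to \fV$.
\item Let $\fM^\sigma$ be the common kernel of the $\sigma(u)_{(n)}$, for $u \in U$ and $n \geqslant 0$. Then $\fV^\sigma$ is a formal vertex algebra with reduction $\A(U^\perp)$, the space $\fM^\sigma$ is a formal module over it, and $\fM=\A(U) \mathbin{\widehat\otimes} \fM^\sigma$.
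\item If $U$ is a complement of $\rad E$, then $\fM^\sigma$ is independent of $U$ and $\sigma$, up to natural isomorphism.
\end{enumerate}
\end{theorem}

In case (3) we call $\Sl(\fM)=\fM^\sigma$ the \emph{slice} of $\fM$. For any symplectic $U$, the theorem gives $\Sl(\fM^\sigma) \cong \Sl(\fM)$.

\begin{proof}
The abelian Lie conformal algebra $\C[\partial]U$ acts on $\A(E)$ by $\lambda$-brackets. Consider its basic complex $\widetilde C$ and its reduced complex $C=\widetilde C/\partial\widetilde C$ \cite{BKV}. The space $\widetilde C^q$ consists of the skewsymmetric maps $U^{\otimes q} \to \A(E)[\lambda_1,\dots,\lambda_q]$. On it $\partial$ acts by $\partial+\sum_i\lambda_i$, which is injective for $q \geqslant 1$.

The basic complex is the Chevalley--Eilenberg complex of the modes $u_{(n)}$, $n \geqslant 0$. As $U$ is symplectic, this is the polynomial de Rham complex in the variables $\partial^nu$, tensored with $\A(U^\perp)$. It is exact in positive degrees. The long exact sequence then gives $\Hgy^q(C)=0$ for $q \geqslant 1$.

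(1) Suppose that a linear lift $\sigma : U \to \fV$ satisfies
$$ [\sigma(u)_\lambda\sigma(v)] \equiv \omega(u,v)+\eps^j r_\lambda(u,v) \pmod{\eps^{j+1}}, \qquad j \geqslant 1. $$
Skewsymmetry and the Jacobi identity say that $r$ is a $2$-cocycle of $C$. Adding $\eps^j\sigma_j$ to $\sigma$ changes $r$ by the coboundary of $\sigma_j$. So $r$ can be removed, and we conclude by induction on $j$.

(2) The degree is bounded below on $\fM/\eps^N$, and $\sigma(u)_{(n)}$ lowers it by $2n+1$. By the algebraic Stone--von Neumann theorem, an $\A(U)$-module $K$ with such a grading equals $\A(U) \otimes K^\sigma$. In particular $K \mapsto K^\sigma$ is exact. So $(\fM/\eps^N)^\sigma$ is free over $\C[\eps]/\eps^N$, with reduction $\A(U^\perp) \otimes M_0$.

(3) Any other complement is the graph of a map $\rho : U \to \rad E$. Take bases of $U$ with $\omega(v^i,v_j)=\delta_{ij}$, and lift $\sum_i\NO{\rho(v_i)v^i}$ to $q \in \fV$. Modulo $\eps$, the operator $q_{(0)}$ is the derivation that sends $u \in U$ to $\rho(u)$ and kills $\rad E$ and $M_0$. It is therefore locally nilpotent on each $\fM/\eps^N$. Applying $\exp(q_{(0)})$, we may assume that the two complements agree.

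Now let two lifts $\sigma,\sigma'$ agree modulo $\eps^j$. The coefficient of $\eps^j$ in $\sigma'-\sigma$ is a $1$-cocycle of $C$, so it has the form $u \mapsto a_{(0)}u$. Then $\exp(\eps^ja_{(0)})\sigma$ agrees with $\sigma'$ modulo $\eps^{j+1}$. The product of these exponentials converges to an automorphism of $\fV$ taking $\sigma$ to $\sigma'$. Since it is built from zero modes, it acts compatibly and naturally on every $\fM$.
\end{proof}

\section{BRST cohomology with nonlinear constraints}\label{s:brst}

We compute completed BRST cohomology in Subsection \ref{ss:formal-brst} and remove the completion in Subsection \ref{ss:comparison}. Subsections \ref{ss:existence} and \ref{ss:composition} construct BRST complexes.

\subsection{BRST elements}

Let $\V$ be conical, with coordinates $u_1,\dots,u_r$ vanishing at $x$. We call $u_1,\dots,u_s$ the \emph{constraints}, and we denote their span in $E$ by $L$. Set $\Cpx(M)=M \otimes \F_s$ and $\Cpx=\Cpx(\V)$. The ghosts have degree $1$, and weights $w(\phi_i)=w_i$ and $w(\phi_i^*)=1-w_i$. Monomials, filtrations and completions extend to $\Cpx(M)$.

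Consider an element $Q \in \Cpx$ of ghost number one, with all $w$-weights at most $1$, of the form
\begin{equation}\label{eq:Q}
Q=\sum_{i=1}^s u_i\phi_i^*+(\text{monomials with at least two factors } \partial^n\phi_j^*).
\end{equation}
It lies in $\Fil^2\Cpx$, with class $Q_\lin=\sum_iu_i\phi_i^*$ in $\gr^2\Cpx$. We call $Q$ a \emph{BRST element centred at $x$} if $Q_{(0)}Q \in \partial\Cpx$. Then $d=Q_{(0)}$ is a differential on each $\Cpx(M)$, and it preserves the filtration. Moreover $L$ is isotropic, because the class of $Q_{(0)}Q$ in $\gr^2\Cpx$ is $\sum_{i,j}\omega(u_i,u_j)\phi_i^*\phi_j^*$ and must vanish.

We say that $Q$ is \emph{regular} if $L \cap \rad E=0$. Given a symmetry $\Delta$ with weights in $\frac12\Z$ on $\V$, set $\Delta(\phi_i)=\Delta(u_i)$ and $\Delta(\phi_i^*)=1-\Delta(u_i)$. We say that $Q$ is \emph{positive} if $\Delta(Q)=1$ and $\Delta(u_i)>0$ for all $i>s$.

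\subsection{Completed cohomology}\label{ss:formal-brst}

\begin{theorem}\label{theorem:formal-brst}
Let $Q$ be regular and $M$ be free. The cohomology of $\Cpx(M)^\wedge$ is concentrated in degree zero. It is a formal module over the formal vertex algebra $\Hgy^0(\Cpx^\wedge)$, with reduction $\Hgy^0(\gr\Cpx(M))=\A(L^\perp/L) \otimes M_0$. There is a natural isomorphism
$$ \Sl\big(\Hgy^0(\Cpx(M)^\wedge)\big) \cong \Sl(M^\wedge). $$
\end{theorem}

\begin{proof}
By regularity, $L$ is a Lagrangian in some symplectic subspace $U \subseteq E$. Let $d_\lin$ be the zero mode of $Q_\lin$. The complex $(\A(U) \otimes \F_s,d_\lin)$ is the tensor product of a Koszul complex and a polynomial de Rham complex, so its cohomology is $\C\mathbf 1$.

Take $\sigma$ as in Theorem \ref{theorem:darboux} and set $Q_\sigma=\sum_i\sigma(u_i)\phi_i^*$. For the zero mode of $Q_\sigma$, the cohomology of $\Cpx(M)^\wedge$ is $(M^\wedge)^\sigma$, which has the stated properties. The differential $d$ is the zero mode of $\eps^{-2}Q$ for the rescaled products. It remains to conjugate one differential into the other.

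Suppose that an automorphism takes $\eps^{-2}Q$ to $Q' \equiv Q_\sigma+\eps^jR$ modulo $\Img\partial$, with $j \geqslant 1$. The operator $\partial$ is injective on $\gr\Cpx$ in nonzero ghost number. So the relation $Q'_{(0)}Q' \in \Img\partial$ gives $d_\lin R=\partial c$ in $\gr\Cpx$, and then $d_\lin c=0$. Since $\gr\Cpx$ has no cohomology in degrees $2$ and $1$, we can write $c=d_\lin b$ and $R-\partial b=d_\lin a$. Lift $a$ to $\Cpx^\wedge$. Then $\exp(\eps^ja_{(0)})Q' \equiv Q_\sigma$ modulo $\eps^{j+1}$ and $\Img\partial$.

The product of these exponentials converges and acts naturally on all $\Cpx(M)^\wedge$. It conjugates the two differentials, because elements of $\Img\partial$ have vanishing zero mode.
\end{proof}

\subsection{Removing the completion}\label{ss:comparison}

The monomial basis identifies $\Cpx(M)$ with the tensor product of $M_0$ and the free supercommutative algebra on the $\partial^nu_i$, $\partial^n\phi_i$ and $\partial^n\phi_i^*$. Let $\delta$ be the Koszul differential $\partial^n\phi_i \mapsto \partial^nu_i$ on this space. Its homology is spanned by the monomials containing no $\partial^n\phi_i$ and no $\partial^nu_i$ with $i \leqslant s$. We call these monomials \emph{reduced}.

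For a monomial $b$, with highest weight $w(b)$, set
$$ \nu(b)=\big({-w(b)},\ \text{number of derivatives},\ \text{number of factors } \partial^n\phi_j^*\big). $$
We order these triples lexicographically. As the ghosts are odd, only finitely many monomials lie above a given triple. For $c \neq 0$, let $\nu(c)$ be the least value of $\nu$ on the monomials of $c$. The sum $\bar c$ of the terms attaining it is the \emph{leading part} of $c$. Note that $\delta$ preserves $\nu$, the degree and $\Delta$. Set $\nu_0=\nu(u_i\phi_i^*)=(-1,0,1)$.

\begin{lemma}\label{lemma:leading}
\begin{enumerate}
\item One has $\nu(a_{(0)}b) \geqslant \nu(a)+\nu(b)-\nu_0$ for $a,b \in \Cpx$.
\item If $c \in \Cpx$ has nonzero ghost number, the leading part of $\partial c$ is $\partial\bar c$, computed in the supercommutative algebra.
\item For $Q$ as in \eqref{eq:Q} and any monomial $b \in \Cpx(M)$, one has $\nu(Q_{(0)}b-\delta b)>\nu(b)$.
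\end{enumerate}
\end{lemma}

\begin{proof}
Take the associated graded for the filtration by $w$, and then for the Li filtration. This accounts for the first two entries of $\nu$. It replaces $u_i$ by $J_i$, the algebra $\Cpx$ by a Poisson vertex superalgebra, and $\Cpx(M)$ by a Poisson module. There, a bracket removes at most one factor $\partial^n\phi_j^*$, and $\partial$ kills only the constants. This proves (1) and (2).

The operator $Q_{(0)}$ becomes a derivation commuting with $\partial$. On $J_i$, on $\phi_i^*$ and on $M_0$, it increases the number of factors $\partial^n\phi_j^*$, because it has ghost number one. By \eqref{eq:Q}, it sends $\phi_i$ to $J_i$ plus terms containing such a factor. This proves (3).
\end{proof}

\begin{theorem}\label{theorem:positive}
Let $Q$ be regular and positive, and let $M$ be free. Set $U=L^\perp/(L+\rad E)$.
\begin{enumerate}
\item There is a natural isomorphism
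$$ \Hgy^\bullet(\Cpx(M)) \cong \delta_{\bullet=0}\, \A(U) \otimes \Sl(M^\wedge)^\alg . $$
\item There are $\Delta$-homogeneous cocycles in $\Fil^1\Cpx^0$ lifting a basis of $L^\perp/L$, and they freely generate $\Hgy^0(\Cpx)$. There are homogeneous cocycles in $\Cpx^0(M)$ lifting a basis of $M_0$, and they freely generate the module $\Hgy^0(\Cpx(M))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a $\Delta$-weight $c$. By positivity, finitely many reduced monomials have weight $c$. Take $p$ larger than all their degrees. We claim that $\Fil^p\Cpx(M)(c)$ is acyclic.

Let $z$ be a nonzero cocycle in it. By Lemma \ref{lemma:leading}, $\delta\bar z=0$. So $\bar z=\delta y$, where $y \in \Fil^p\Cpx(M)(c)$ and $\nu(y)=\nu(z)$. Then $z-dy$ has larger $\nu$. The process stops after finitely many steps, which proves the claim.

For fixed $q$, the maps $\Fil^q\Cpx(M)(c) \to \Fil^q\Cpx(M)(c)/\Fil^p\Cpx(M)(c)$ are thus surjective quasi-isomorphisms for all large $p$. Passing to the limit, the inclusion
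$$ \Cpx(M)_\eps \longrightarrow (\Cpx(M)^\wedge)^{\mathrm{fin}} $$
is a quasi-isomorphism. Setting $\eps=1$ is exact on graded modules, so $\Hgy^\bullet(\Cpx(M))=\Hgy^\bullet(\Cpx(M)^\wedge)^\alg$.

By Theorems \ref{theorem:darboux} and \ref{theorem:formal-brst}, the completed cohomology is $\A(U) \mathbin{\widehat\otimes} \Sl(M^\wedge)$. The weights of $L^\perp/L$ are positive, so each $\Delta$-weight space has finite rank over $\C[[\eps]]$. This gives (1).

For (2), lift the two bases to homogeneous elements of the completed cohomology. The quasi-isomorphism provides representatives in $\Cpx_\eps$ and $\Cpx(M)_\eps$. The monomials in these lifts form a basis modulo $\eps$. By finiteness of the rank in each weight, they form a basis at $\eps=1$.
\end{proof}

\subsection{Existence of BRST elements}\label{ss:existence}

\begin{proposition}\label{proposition:existence}
Let $\Delta$ be a symmetry with weights in $\frac12\Z$. Assume that $\Delta(u_i) \leqslant \frac12$ for $i \leqslant s$, that $\Delta(u_i) \geqslant \frac12$ for $i>s$, and that $L$ is isotropic. Then there is a positive BRST element with constraints $u_1,\dots,u_s$.
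\end{proposition}

\begin{proof}
Every factor of a reduced monomial has $\Delta$-weight at least $\frac12$. Hence $\delta$ has no homology in either of the following cases:
\begin{enumerate}
\item[(a)] ghost number $3$ and weight $0$;
\item[(b)] ghost number $2$, weight $1$ and degree at least $3$.
\end{enumerate}

Consider pairs $(Q,S)$ of $\Delta$-weight $1$ and $w$-weights at most $1$, where $Q$ has the form \eqref{eq:Q}, $S \in \Fil^3\Cpx^2$, and $S \equiv Q_{(0)}Q$ modulo $\Img\partial$. Since $L$ is isotropic, $Q=\sum_iu_i\phi_i^*$ and $S=Q_{(0)}Q$ form such a pair. If $S \neq 0$, we shall increase $\nu(S)$. This can happen only finitely often, so we eventually reach $S=0$.

The Jacobi identity in $\Cpx/\partial\Cpx$ gives $Q_{(0)}S=\partial c$, with $c$ of ghost number $3$ and weight $0$. If $\delta\bar S=0$, set $b=0$. Otherwise Lemma \ref{lemma:leading} gives $\delta\bar S=\partial\bar c$, so $\delta\bar c=0$, and $\bar c=\delta b$ by (a). In both cases $\bar S-\partial b$ is a $\delta$-cycle of type (b), because $\partial b$ has degree at least $4$. Write $\bar S-\partial b=\delta R$, where all monomials of $R$ have $\nu=\nu(S)$.

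These monomials contain at least two factors $\partial^n\phi_j^*$, as those of $S$ do. In particular $R \in \Fil^3\Cpx$ and $\nu(S)>\nu_0$. Set
$$ Q'=Q-\tfrac12R, \qquad S'=S-\partial b-Q_{(0)}R+\tfrac14R_{(0)}R . $$
Then $(Q',S')$ is a pair of the same kind, and $\nu(S')>\nu(S)$ by Lemma \ref{lemma:leading}.
\end{proof}

\subsection{Composition of two reductions}\label{ss:composition}

\begin{lemma}\label{lemma:composition}
Assume that $\Delta(Q)=1$, that $\Delta$ is bounded below on $\Cpx$, and that $\Hgy^\bullet(\Cpx)$ is concentrated in degree zero. Let $Q' \in \Hgy^0(\Cpx) \otimes \F_{s'}$ have ghost number one, with $Q'_{(0)}Q' \in \Img\partial$. Then there is $Q'' \in \Cpx \otimes \F_{s'}$ of ghost number one, with $Q''_{(0)}Q'' \in \Img\partial$, and a natural isomorphism
$$ \Hgy^\bullet\big(\Cpx(M) \otimes \F_{s'},Q''_{(0)}\big) \cong \Hgy^\bullet\big(\Hgy^0(\Cpx(M)) \otimes \F_{s'},Q'_{(0)}\big). $$
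Here $M$ is any $\Delta$-graded module, with weights bounded below, such that $\Hgy^\bullet(\Cpx(M))$ is concentrated in degree zero.
\end{lemma}

\begin{proof}
Give the generators of $\F_{s'}$ the weight $\frac12$. The weights of $\F^n_{s'}$ are then at least $n^2/2s'$. Lift $Q'$ to a $d$-cocycle $Q_1 \in \Cpx^0 \otimes \F^1_{s'}$, and choose $c \geqslant 0$ such that its weights are at most $1+c$. We look for $Q_n \in \Cpx^{1-n} \otimes \F^n_{s'}$ such that
$$ dQ_n \equiv -\frac12\sum_{0<i<n}Q_{i(0)}Q_{n-i} \pmod{\Img\partial}. $$

For $n \neq 0$, the operator $\partial$ is injective on $\Cpx \otimes \F^n_{s'}$ and on its $d$-cohomology. So the $d$-cohomology of the cokernel of $\partial$ is $(\Hgy^0(\Cpx) \otimes \F^n_{s'})/\Img\partial$, placed in degree zero. By the Jacobi identity, the right-hand side above is closed. It is exact for $n=2$ by the assumption on $Q'$, and for $n>2$ because of its degree.

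We can choose $Q_n$ with weights at most $1+cn$. This linear bound eventually falls below the quadratic one, so $Q_n=0$ for large $n$. Set $Q''=Q+\sum_nQ_n$.

Let $\tau(M) \subseteq \Cpx(M)$ be the sum of the components of negative ghost number and the cocycles of ghost number zero. All $Q_n$ lie in the subalgebra $\tau(\V) \otimes \F_{s'}$. We get maps of complexes, compatible with products,
$$ \Cpx(M) \otimes \F_{s'} \hookleftarrow \tau(M) \otimes \F_{s'} \twoheadrightarrow \Hgy^0(\Cpx(M)) \otimes \F_{s'} . $$
The cokernel of the first and the kernel of the second have the form $K \otimes \F_{s'}$, with $K$ acyclic for $d$.

Let $\eta$ be a weight-preserving contraction of $K$. Then $[Q''_{(0)},\eta]=1+N$, where $N=\sum_n[Q_{n(0)},\eta]$. The $n$-th term raises the ghost number in $\F_{s'}$ by $n$, and the weight by at most $cn$. The same comparison of bounds shows that $N$ is locally nilpotent. So the null-homotopic map $1+N$ is invertible, and $K \otimes \F_{s'}$ is acyclic.
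\end{proof}

\section{Affine W-algebras}\label{s:W}

We place the Drinfeld--Sokolov complex in the framework of Section \ref{s:brst}, and deduce that it preserves slices. We then prepare the passage from free modules to the whole Kazhdan--Lusztig category.

\subsection{The Drinfeld--Sokolov complex}\label{ss:DS}

The objects of $\KL^k(\g)$ are the $\Z$-graded $\V^k(\g)$-modules whose components are finite-dimensional and vanish in low degrees. Allowing direct sums of shifted modules changes nothing below. We denote the grading operator by $D$ and use it as conical weight. For a free module $P$, we take $P_0$ stable under $\g$.

Let $H \in \g$ define a \emph{good grading} for $f$. This means that the grading is integral, $f \in \g_{-2}$ and $\g^f \subseteq \g_{\leqslant 0}$. Then $[\g_0,f]=\g_{-2}$ and $\dim\g^f=\dim\g_0+\dim\g_1$ \cite{EK}. Choose an $\sl_2$-triple $(e,h,f)$ with $e \in \g_2$ and $h \in \g_0$. Then $\g^e \subseteq \g_{\geqslant 0}$, and the Slodowy slice is $S_f=f+\g^e$.

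Equip $\g_1$ with the symplectic form $-(f|[\cdot,\cdot])$, and denote the generators of $\A(\g_1)$ by $\psi_y$. Set $\psi_y=0$ for $y \in \g_{\geqslant 2}$. The algebra $\V^k(\g) \otimes \A(\g_1)$ is conical, with $w(y)=1$ and $w(\psi_y)=\frac12$. For a homogeneous basis $y_i$ of $\g_{\geqslant 1}$, the element
\begin{equation}\label{eq:DS}
Q=\sum_i\big(y_i+\psi_{y_i}-(f|y_i)\big)\phi_i^*-\frac12\sum_{i,j}\NO{\phi_{[y_i,y_j]}\phi_i^*\phi_j^*}
\end{equation}
satisfies $Q_{(0)}Q=0$ \cite{KRW}. The sign convention of \cite{KRW} replaces $f$ by the conjugate element $-f$. Write $\Hgy_{f,H}(M)$ for the degree zero cohomology of $\Cpx(M \otimes \A(\g_1))$. We set $\Hgy_f=\Hgy_{f,h}$ and $\W^k(\g,f)=\Hgy_f(\V^k(\g))$.

For every $\xi \in S_f$, the constraints vanish at $(\xi,0)$, so $Q$ is a BRST element centred at this point. There $\rad E=\g^\xi$. If $y \in \g^\xi \cap \g_{\geqslant 1}$, the lowest component of $y$ commutes with $f$, so $y=0$. Hence $Q$ is regular, and
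\begin{equation}\label{eq:dimension}
\dim L^\perp/L=\dim\g+\dim\g_1-2\dim\g_{\geqslant 1}=\dim\g^f .
\end{equation}
At $\xi=f$ we have $L^\perp=L \oplus \g^f$. At this point $Q$ is positive for $\Delta_H=D-\frac12H$, where $\psi_y$ has weight $\frac12$. Theorem \ref{theorem:positive} gives a natural isomorphism
\begin{equation}\label{eq:W-slice}
\Hgy_{f,H}(P) \cong \Sl(P^\wedge_f)^\alg \qquad \text{for $P$ free},
\end{equation}
where the right-hand side is formed with $\Delta_H$.

\subsection{Slices of W-algebras}\label{ss:slices}

Take $H=h$, and let $\g^\natural$ be the centraliser of the triple. It acts on the complex by derivations and kills $Q$. Theorem \ref{theorem:positive}(2) recovers the result of \cite{KW} that $\W=\W^k(\g,f)$ is conical for $\Delta_h$, with a space of generators isomorphic to $\g^f$. It also shows that $\Hgy_f(P)$ is a free $\W$-module, with a space of generators isomorphic to $P_0$. Both identifications respect $\Delta_h$ and $\g^\natural$.

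\begin{proposition}\label{proposition:slices}
The associated variety of $\W$ is $S_f$. For $\xi \in S_f$ and $P$ free, there is a natural isomorphism
$$ \Sl\big(\Hgy_f(P)^\wedge_\xi\big) \cong \Sl(P^\wedge_\xi). $$
It respects the symmetries given by reductive subalgebras of $\g^\natural$ fixing $\xi$. It also respects $\Delta_{h+Z}$, for $Z \in \g^\natural$ semisimple with $[h+Z,\xi]=-2\xi$.
\end{proposition}

\begin{proof}
Write $\Cpx(P)$ for the complex. Let $J_i$ and $m_j$ be the cocycles given by Theorem \ref{theorem:positive}(2). An element of $\Cpx^0$ defines a function on $\g \times \g_1^*$, which we restrict to $S_f \times \{0\}$. Coboundaries restrict to zero. The restrictions of the $J_i$ are homogeneous for the contracting action of $\C^\times$ on $S_f$, and their differentials at $f$ form a basis. So they form a coordinate system on $S_f$. This proves the first assertion.

Now complete at $(\xi,0)$. The differentials of the $J_i$ lie in $L^\perp$, because the $J_i$ are cocycles. They are independent on $T_\xi S_f$, on which $L$ vanishes. By \eqref{eq:dimension}, they form a basis of $L^\perp/L$. Next, the classes of the $m_j$ in $\gr^0\Cpx(P)=P_0$ form a square matrix depending polynomially on $\xi$. Its determinant is homogeneous and nonzero at $f$, so it is a nonzero constant.

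Consider the natural map
$$ \Hgy_f(P)[\eps^{\pm1}] \longrightarrow \Hgy^0(\Cpx(P)^\wedge)[\eps^{-1}], $$
together with its analogue for $\W$. They respect the rescaled products. The images of $\eps^{-1}(J_i-J_i(\xi))$ and of the $m_j$ have no pole in $\eps$, and these elements generate the Rees module. So we obtain a map $\Hgy_f(P)^\wedge_\xi \to \Hgy^0(\Cpx(P)^\wedge)$ of topologically free modules. By the previous paragraph it is bijective modulo $\eps$, hence bijective. Theorem \ref{theorem:formal-brst} identifies the slice of the target with $\Sl(P^\wedge_\xi \mathbin{\widehat\otimes} \A(\g_1))=\Sl(P^\wedge_\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:formal}]
The group $G$ acts on $\V^k(\g)$, and $\xi$ is conjugate to $f_2$. Applying Proposition \ref{proposition:slices} twice, we get
$$ \Sl\big(\W^k(\g,f_1)^\wedge_\xi\big) \cong \Sl\big(\V^k(\g)^\wedge_\xi\big) \cong \Sl\big(\V^k(\g)^\wedge_{f_2}\big) \cong \Sl\big(\W^k(\g,f_2)^\wedge_{f_2}\big). $$
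The Poisson tensor of $S_{f_2}$ vanishes at $f_2$, so the last term is $\W^k(\g,f_2)^\wedge_{f_2}$. Theorem \ref{theorem:darboux} gives the decomposition. For the commuting fields, take a basis of a Lagrangian in $\C^{2s}$.
\end{proof}

\subsection{The Kazhdan--Lusztig category}

We use the following theorem.

\begin{theorem}[\cite{Ara}]\label{theorem:arakawa}
For $M \in \KL^k(\g)$, the Drinfeld--Sokolov cohomology of $M$ is concentrated in degree zero. In particular, $\Hgy_f$ is exact on $\KL^k(\g)$.
\end{theorem}

For dual bases $x_a,x^a$ of $\g$, the Casimir operator
$$ \Omega=2(k+h^\vee)D-\sum_a\Big(x_{a(0)}x^a_{(0)}+2\sum_{n>0}x_{a(-n)}x^a_{(n)}\Big) $$
commutes with the action of $\V^k(\g)$. Let $\KL(c,d_0)$ be the subcategory of modules with degrees at least $d_0$ on which $\Omega-c$ is locally nilpotent. Every object of $\KL^k(\g)$ is a direct sum of objects of such subcategories.

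\begin{lemma}\label{lemma:blocks}
\begin{enumerate}
\item Each object of $\KL^k(\g)$ is functorially a quotient of an increasing union of free modules. The same holds within $\KL(c,d_0)$.
\item Let $H$ define an integral grading of $\g$. The $\Delta_H$-weights of $P_0$ have a lower bound that is independent of the free module $P \in \KL(c,d_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restrict $M$ to $\g[t]$ and induce back at level $k$. The result surjects onto $M$. It is the union of the free modules induced from the truncations $M_{\leqslant d}$. Within $\KL(c,d_0)$, take generalised eigenspaces of $\Omega$. They are graded direct summands, so they are again free over $\mathcal U(\g[t^{-1}]t^{-1})$.

(2) Suppose that $P_0 \cong P/\g[t^{-1}]t^{-1}P$ contains the $\g$-module of highest weight $\lambda$ in degree $d$. Then $c=2(k+h^\vee)d-(\lambda|\lambda+2\rho)$, so $|\lambda|^2 \leqslant C(1+|d|)$. The $\Delta_H$-weights of this module are at least $d-C'\sqrt{1+|d|}$. This is bounded below for $d \geqslant d_0$.
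\end{proof}

\section{Reduction by stages for W-algebras}\label{s:stages}

Subsection \ref{ss:general} identifies the cohomology of a positive second reduction. Theorems \ref{main:criterion}, \ref{main:iterated} and \ref{main:typeA} follow from it. The last subsection proves Theorem \ref{main:obstruction}.

\subsection{The cohomology of the second stage}\label{ss:general}

Let $H$ define a good grading for $f_2$. Let $(e_1,h_1,f_1)$ be an $\sl_2$-triple such that
\begin{equation}\label{eq:position}
e_1 \in \g_2, \qquad f_1 \in \g_{-2}, \qquad f_2 \in S_{f_1}.
\end{equation}
Then $H-h_1$ centralises the triple. So $\Delta=\Delta_H$ is a symmetry of $\W_1=\W^k(\g,f_1)$ at the point $f_2$. The generator attached to $y \in \g^{f_1} \cap \g_j$ has $\Delta$-weight $1-\frac j2$. The conical weight of $\W_1$ remains $w=\Delta_{h_1}$.

\begin{theorem}\label{theorem:general}
Let $Y$ be a symplectic space, placed in weight $\frac12$ for $w$ and $\Delta$. Let $Q$ be a positive BRST element for $\W_1 \otimes \A(Y)$, centred at $(f_2,0)$, with $s'$ constraints of $\Delta$-weights at most $\frac12$. Then there is a natural isomorphism
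$$ \Hgy^\bullet\big(\Hgy_{f_1}(M) \otimes \A(Y) \otimes \F_{s'},Q_{(0)}\big) \cong \delta_{\bullet=0}\, \Hgy_{f_2}(M) \otimes \A(U), \qquad M \in \KL^k(\g), $$
where $U$ is symplectic of dimension $\dim\g^{f_1}-\dim\g^{f_2}+\dim Y-2s'$.
\end{theorem}

\begin{proof}
Denote the left-hand side by $T^\bullet(M)$.

\emph{Step 1: free modules.} Reducing Proposition \ref{proposition:slices} modulo $\eps$, we see that $\rad E \cong \g^{f_2}$ as $\Delta$-graded spaces. Its weights are at least $1$, because the grading is good. So $Q$ is regular. For $P$ free, Theorem \ref{theorem:positive}, Proposition \ref{proposition:slices} and \eqref{eq:W-slice} give
$$ T^\bullet(P) \cong \delta_{\bullet=0}\, \A(U) \otimes \Sl(P^\wedge_{f_2})^\alg \cong \delta_{\bullet=0}\, \A(U) \otimes \Hgy_{f_2,H}(P). $$
The special case $f_1=f_2$, $Y=0$, $Q=0$ gives $\Hgy_{f_2}(P) \cong \Hgy_{f_2,H}(P)$. This proves the theorem for free modules, including $\V^k(\g)$. It extends to increasing unions of free modules, since cohomology commutes with filtered colimits.

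\emph{Step 2: vanishing in positive degrees.} By Theorem \ref{theorem:arakawa}, $T^\bullet$ turns short exact sequences into long ones. We may assume that $M \in \KL(c,d_0)$. By Lemma \ref{lemma:blocks} and exactness, the $w$-weights of $\Hgy_{f_1}(N)$ have a lower bound independent of $N \in \KL(c,d_0)$.

For a given number $b$, the elements with $w$-weights at most $b$ form a subcomplex of the complex computing $T^\bullet(N)$. This subcomplex is an exact functor of $N$. Its ghost numbers are bounded independently of $N$.

Take a class in $T^n(M)$ with $n>0$, represented in weights at most $b$. Choose an exact sequence $0 \to M' \to P \to M \to 0$ in $\KL(c,d_0)$, with $P$ a union of free modules. Since $T^n(P)=0$, the connecting map $T^n(M) \to T^{n+1}(M')$ is injective. The image of our class is again represented in weights at most $b$. Repeating this, we exceed the bound on the ghost number. So the class is zero.

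\emph{Step 3: conclusion.} The functor $T^0$ is now right exact. It agrees with the exact functor $\Hgy_{f_2}(-) \otimes \A(U)$ on unions of free modules. By Lemma \ref{lemma:blocks}(1), the two functors are naturally isomorphic on $\KL^k(\g)$. In particular $T^0$ is exact. For a sequence as in Step 2, it follows that $T^{-1}(M)=\ker(T^0(M') \to T^0(P))=0$. Finally $T^{-n}(M) \cong T^{-n+1}(M')$ for $n \geqslant 2$, and these groups vanish by induction.
\end{proof}

\subsection{Sufficient condition on the orbits}\label{ss:criterion}

\begin{lemma}\label{lemma:position}
Let the grading be good for $f_2$, and let $f_1 \in \g_{-2}$. Then $f_1$ belongs to an $\sl_2$-triple with $e_1 \in \g_2$. The generic point of $S_{f_1} \cap \g_{-2}$ is conjugate to $f_2$ under the connected group $G_0$ with Lie algebra $\g_0$.
\end{lemma}

\begin{proof}
The first assertion is the graded Jacobson--Morozov theorem. We have $\g_{-2}=[\g_0,f_1] \oplus (\g^{e_1} \cap \g_{-2})$, so the action map $G_0 \times (S_{f_1} \cap \g_{-2}) \to \g_{-2}$ is dominant. The orbit $G_0f_2$ is open in $\g_{-2}$, so it meets $S_{f_1} \cap \g_{-2}$ in a nonempty open set.
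\end{proof}

\begin{proof}[Proof of Theorem \ref{main:criterion}]
The group $G$ acts on all objects of $\KL^k(\g)$, so we may replace $f_1$ and $f_2$ by conjugates. By Lemma \ref{lemma:position}, we may assume \eqref{eq:position}.

Let $E=T^*_{f_2}S_{f_1}$, graded by $\Delta$. The form $\omega$ pairs $E(c)$ with $E(1-c)$, and its radical $\g^{f_2}$ has weights at least $1$. So $E(\frac12)$ is symplectic. Let $L$ be the sum of the $E(c)$ with $c \leqslant 0$ and of a Lagrangian in $E(\frac12)$. It is isotropic, of dimension $\frac12(\dim\g^{f_1}-\dim\g^{f_2})=s$.

Take generators of $\W_1$ that are homogeneous for $w$ and $\Delta$, and subtract their values at $f_2$. After a linear change in $\Delta$-weight $\frac12$, block triangular with respect to $w$, the first $s$ of these coordinates span $L$. Proposition \ref{proposition:existence} provides $Q$. Theorem \ref{theorem:general} applies with $Y=0$ and $U=0$.
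\end{proof}

\begin{remark}\label{remark:necessary}
There is a converse. Let $H=h_1+Z$, with $Z \in \g^\natural$, define an integral grading. Let $Q$ be a regular BRST element for $\W_1$, centred at $\xi \in S_{f_1} \cap \Orb_2$ and positive for $\Delta_H$. Assume that its cohomology has no element of weight $\frac12$, as is true of a W-algebra. Then $\xi \in \g_{-2}$, and $\g^\xi \cong \rad E \subseteq L^\perp/L$ has weights at least $1$. So $H$ is good for $\xi$, and \eqref{condition} holds.
\end{remark}

\subsection{Iterated Drinfeld--Sokolov reductions}\label{ss:iterated}

Let $\g^\natural$ be the centraliser of $(e_1,h_1,f_1)$. By \cite[Theorem 2.4]{KRW}, the generators of $\W_1$ of $w$-weight one are currents $J^y$, $y \in \g^\natural$. They generate a universal affine vertex algebra, and their zero modes give the action of $\g^\natural$. Each $J^y$ is $y$ plus terms quadratic in the $\psi$'s and the ghosts. So it restricts to the function $(y|\cdot)$ on $S_{f_1}$.

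\begin{proof}[Proof of the isomorphism in Theorem \ref{main:iterated}]
Set $f_2=f_1+f_0$ and $H=h_1+h_0$. This is the Dynkin grading of $f_2$, and \eqref{eq:position} holds. The complex defining $\Hgy^\bullet_{f_0}$ is given by \eqref{eq:DS}, with $Y=\g^\natural_1$ and constraints $J^y+\psi_y-(f_0|y)$ for $y \in \g^\natural_{\geqslant 1}$. These constraints vanish at $(f_2,0)$ and have $\Delta$-weights at most $\frac12$.

The other currents and the $\psi_y$ have positive weights. The generators coming from $V_a \otimes V_b$, with $a \geqslant 1$, have weights at least $1+\frac{a-b}2$, which is positive by hypothesis. So Theorem \ref{theorem:general} applies. Finally,
$$ \dim\g^{f_1}-\dim\g^{f_2}=\sum_{a,b}m_{a,b}\max(b-a,0), \qquad 2s'-\dim Y=\sum_b b\,m_{0,b}. $$
The difference is $\sum_{a \geqslant 1}m_{a,a+1}$.
\end{proof}

The two parts of the next corollary are \cite[Conjecture 4]{GJ2} and \cite[Conjecture A]{CFLN}.

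\begin{corollary}
Let $f \in \sl_n$ have Jordan type $(a_1 \geqslant \dots \geqslant a_r)$, and set $n_i=a_i+\dots+a_r$.
\begin{enumerate}
\item Let $f_1$ have type $(a_1,\dots,a_j,1^p)$, where $p=n_{j+1}$. Let $f_0 \in \sl_p$ have type $(a_{j+1},\dots,a_r)$. Then $\Hgy_{f_0}\Hgy_{f_1}$ is naturally isomorphic to $\Hgy_f$ on $\KL^k(\sl_n)$. If $\ell$ is the level of the $\sl_p$-currents, there is an embedding $\W^\ell(\sl_p,f_0) \hookrightarrow \W^k(\sl_n,f)$.
\item Let $f^{(i)} \in \sl_{n_i}$ have type $(a_i,1^{n_i-a_i})$. Then $\Hgy_{f^{(r)}} \cdots \Hgy_{f^{(1)}}$ is naturally isomorphic to $\Hgy_f$ on $\KL^k(\sl_n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A summand $V_a \otimes V_b$ with $a,b \geqslant 1$ has $a=a_i-1$ and $b=a_{i'}-1$, for some $i \leqslant j<i'$. So $b \leqslant a$, and the isomorphism of Theorem \ref{main:iterated} holds with $U=0$. For the embedding, apply the exact functor $\Hgy_{f_0}$ to $\V^\ell(\sl_p) \hookrightarrow \W^k(\sl_n,f_1)$.

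(2) Apply (1) to the partitions $(a_1,\dots,a_i,1^{n_{i+1}})$ in turn. We must check that each isomorphism $\theta$ matches the currents of $\mathfrak r=\sl_{n_{i+1}}$, since these define the next reduction.

The algebra $\mathfrak r$ centralises both triples, so it is a symmetry. Hence $\theta$ is $\mathfrak r$-equivariant and preserves the Dynkin weights. For $y \in \mathfrak r$, let $\widetilde J^y$ be the current in the iterated reduction and $J^y$ the current in the target. Then $\theta(\widetilde J^y)-J^y$ has weight one and vanishing zero mode. It is therefore the current of a central element of the reductive centraliser. This defines an $\mathfrak r$-equivariant map from $\mathfrak r$ to a trivial module. Such a map is zero.
\end{proof}

\begin{example}\label{example:failure}
In $\sl_6$, define $f_1 : b_1 \mapsto b_2$ and $f_0 : a_1 \mapsto a_2 \mapsto a_3 \mapsto a_4$, the other basis vectors being sent to zero. Here $m_{1,3} \neq 0$. Let $M$ be the simple quotient of $\V^k(\sl_6)$ at the admissible level $k=-6+\frac73$. By \cite{Ara}, its associated variety is $X=\{\xi \mid \xi^3=0\}$, that of $\Hgy_f(M)$ is $X \cap S_f$, and $\Hgy_f(M)=0$ when $f \notin X$. So $\Hgy_{f_1+f_0}(M)=0$.

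Now define $y$ by $a_1 \mapsto b_1$ and $b_2 \mapsto -a_4$. Then $\xi=f_1+f_0+y$ lies in $X \cap S_{f_1}$, and the constraints of $\Hgy_{f_0}$ vanish at $\xi$. Evaluation at $\xi$ kills the coboundaries but not the vacuum. So $\Hgy_{f_0}\Hgy_{f_1}(M) \neq 0$. Thus the two functors do not agree in general, even up to a free field factor.
\end{example}

\subsection{All pairs of orbits in type A}\label{ss:typeA}

Take a finite family of integer intervals $[a,a']$, with one basis vector $v_i$ for each point $i$ of each interval. Let $H$ act on $v_i$ by $2i$, up to a common scalar. Let $f$ send $v_i$ to $v_{i-1}$ in the same interval, with $fv_a=0$. Then $f \in \g_{-2}$, and its Jordan type is given by the lengths of the intervals. A nonzero map of degree $2d$ from $[a,a']$ to $[b,b']$ that commutes with $f$ is unique up to a scalar. It exists exactly when
\begin{equation}\label{eq:intervals}
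b-a' \leqslant d \leqslant \min(b-a,\,b'-a').
\end{equation}

Let $\mu$ be obtained from a partition $\lambda$ by replacing two parts $p,q$ by $p-1,q+1$, where $p \geqslant q+2$ and $q \geqslant 0$. We call this an \emph{elementary move}. Such moves generate the closure order.

\begin{lemma}\label{lemma:move}
For an elementary move, there are $f_1,f_2 \in \g_{-2}$, of types $\mu$ and $\lambda$, such that the grading is even and good for $f_2$, and $\g^{f_1} \subseteq \g_{\leqslant 2}$.
\end{lemma}

\begin{proof}
Represent a part $l$ of $\lambda$ by $[0,l-1]$ if $l>q$, and by $[1,l]$ if $l \leqslant q$. For these intervals, $b>a$ implies $b' \leqslant q \leqslant a'$. By \eqref{eq:intervals}, the grading is good for $f_2$. To define $f_1$, replace $[0,p-1]$ and $[1,q]$ by $[1,p-1]$ and $[0,q]$. The graded vector space is unchanged. All intervals start at $0$ or $1$, so \eqref{eq:intervals} gives $d \leqslant 1$.
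\end{proof}

\begin{proof}[Proof of Theorem \ref{main:typeA}(1)]
Join the two partitions by elementary moves, and argue by induction on their number. For the move at $f_1$, Lemma \ref{lemma:move} and Theorem \ref{main:criterion} give a BRST element $Q$. The generators of $\W_1$ have nonnegative $\Delta$-weights, so $\Delta$ is bounded below on the complex. By Lemma \ref{lemma:blocks}, it is also bounded below on $\Hgy_{f_1}(M)$ for $M \in \KL(c,d_0)$. The induction hypothesis gives an element $Q'$ for the remaining moves. Lemma \ref{lemma:composition} merges $Q$ and $Q'$, and the case of a general $M$ follows by taking direct sums.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:typeA}(2)]
Embeddings can be composed, so it suffices to treat an elementary move, with $m=1$.

Let $B=[1,p-1]$. Let $A_1=[0,q],A_2,\dots,A_s$ be the intervals of $\mu$ that start at $0$ and end before $p-1$. By \eqref{eq:intervals}, $\g^{f_1} \cap \g_2$ has a basis of maps $A_i \to B$. Let $x_1,\dots,x_s$ be the corresponding generators of $\W_1$. They have $\Delta$-weight zero, and they are coordinates on $S_{f_1} \cap \g_{-2}$. We choose them to be eigenvectors of the torus $T$ that rescales the intervals.

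Along the line $x_2=\dots=x_s=0$, only the block of $f_1$ on $A_1 \oplus B$ varies. By Lemma \ref{lemma:position}, applied to this block, the generic point of the line has type $\lambda$. The torus $T$ is transitive on the nonzero points of the line, so we may take $f_2=(1,0,\dots,0)$.

The weights are nonnegative, so $(\W_1^\wedge)^\alg$ is a vertex algebra. It contains $\W_1$, and $x=x_1$ is invertible in it. Let $J$ be the current of the cocharacter that rescales $B$. Its zero mode has integer eigenvalues on $\W_1$. We have $[J_\lambda x]=x$, $[x_\lambda x]=0$, and $[J_\lambda J]=\kappa\lambda$ for some $\kappa \in \C$. Set
$$ \beta=\NO{x^{-1}J}+\tfrac12(\kappa-3)\,\partial(x^{-1}). $$
The Wick formula gives $[\beta_\lambda x]=1$ and $[\beta_\lambda\beta]=0$. It also shows that $J-\NO{x\beta}$ is a multiple of $\partial\log x$, which has vanishing zero mode.

Split off the pair $\eps^{-1}(x-1)$, $\eps^{-1}\beta$ by Theorem \ref{theorem:darboux}(2). Then apply Theorem \ref{theorem:darboux} to its commutant. As a symmetry, use a cocharacter $\rho$ of $T$ that fixes $x$ and has weight one on $x_2,\dots,x_s$. We obtain further pairs $\gamma_i,\beta_i$, for $2 \leqslant i \leqslant s$, where $\gamma_i$ has $\Delta$-weight zero and $\rho$-weight one. Step 1 of the proof of Theorem \ref{theorem:general} identifies the slice, so
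$$ (\W_1^\wedge)^\alg \cong \C[[x-1,\gamma_2,\dots,\gamma_s]] \otimes_{\C[x,\gamma_2,\dots,\gamma_s]} \A(\C^{2s}) \otimes \W^k(\sl_n,f_2). $$

Take $a \in \W_1$ homogeneous for $\Delta$, $\rho$ and $J_{(0)}$. Expand it in monomials, with coefficients in $\C[[x-1]]$. Its $\Delta$-weight allows only finitely many monomials in the variables of positive weight. For each of them, the $\rho$-weight fixes the total degree in $\gamma_2,\dots,\gamma_s$. So the expansion is finite.

Finally, $J_{(0)}=(\NO{x\beta})_{(0)}$. Each coefficient is thus an eigenvector of $x\frac{d}{dx}$ with integer eigenvalue, that is, a Laurent monomial in $x$. Hence $a$ lies in $\mathcal D^{\mathrm{ch}}(\C^\times \times \C^{s-1}) \otimes \W^k(\sl_n,f_2)$.
\end{proof}

\subsection{An obstruction in other types}\label{ss:obstruction}

Let $s=1$. The classical limit of an element $Q$ of ghost number one is $l\phi^*$, for some $l \in \C[S_{f_1}]$. The classical BRST complex is $K=\C[S_{f_1}] \otimes \bigwedge(\phi,\phi^*)$, with differential $\{l\phi^*,\cdot\}$.

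\begin{proof}[Proof of Theorem \ref{main:obstruction}]
By \cite{Slo}, $\C[S_{f_1}]$ is flat over $\C[\g]^G$. Its fibre at zero is the coordinate ring of $X_0=\C^2/\Gamma$, for a finite subgroup $\Gamma \subseteq \mathrm{SL}_2$. Outside types A and B, the group $\Gamma$ is not cyclic.

Suppose that $\C[\g]^G \to K$ is a quasi-isomorphism. By flatness, the complex $\C[X_0] \otimes \bigwedge(\phi,\phi^*)$ then has cohomology $\C$, in degree zero. In particular $l \neq 0$ on $X_0$, since otherwise $\phi$ would give a nonzero class. Let $C$ be the zero scheme of $l$ in $X_0$. The ideal generated by $\phi$ and $l$ is acyclic. So the derivation $\{l,\cdot\}$ of $\C[C]$ is surjective, with kernel $\C$.

Choose $y$ with $\{l,y\}=1$ on $C$. The Poisson bracket vanishes at the singular point, so $C$ avoids this point. The same equation shows that $C$ is smooth and that $\{l,\cdot\}$ vanishes nowhere on it. Thus the kernel and cokernel of $\{l,\cdot\}$ are the de Rham cohomology groups of $C$. Hence $C$ is an affine line.

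The preimage of $C$ in $\C^2$ is then a disjoint union of closed affine lines, permuted simply transitively by $\Gamma$. By the Abhyankar--Moh--Suzuki theorem \cite{AM,Suz}, one of them is $\{p=0\}$, where $(p,q)$ is a polynomial coordinate system on $\C^2$. On each of the others, $p$ does not vanish, so it is constant. The lines are therefore level sets of $p$. It follows that each element of $\Gamma$ sends $p$ to $\alpha p+\alpha'$, for some scalars $\alpha,\alpha'$. This embeds $\Gamma$ in the affine group of the line, whose finite subgroups are cyclic. This is a contradiction.
\end{proof}

\end{document}
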